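\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\spinc}{\mathfrak s}
\newcommand{\Filt}{\mathcal F}
\newcommand{\CFK}{CFK^\infty}
\newcommand{\CFa}{\widehat{CF}}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}

\title[Knot Floer homology of cables]{On the knot Floer homology of cables:\\ the full filtration and the involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

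\begin{document}

\begin{abstract}
We prove that the knot Floer complex of the $(p,q)$ cable of a knot $K$ becomes that of $K$ after any one of $p$ explicit changes of filtration. This holds for all $p$ and $q$, and for null-homologous knots in any closed three-manifold. It leads to a closed formula for the $\Z\oplus\Z$ filtration of the cable. For knots in the three-sphere we also determine the involution $\iota$ on the full complex of every cable. Odd cables remember the involution of the companion, and even cables forget it. Applications include cabling formulas for $V_s$, $\nu^+$ and $\tau_\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

The knot Floer complex $\CFK(K)$ of Ozsv\'ath--Szab\'o \cite{OSKnots} and Rasmussen \cite{Ras} is a chain complex over $\F[U,U^{-1}]$, where $\F=\Z/2\Z$. Its generators have positions $(i,j)\in\Z^2$, and its $\Z\oplus\Z$ filtered homotopy type is an invariant of $K$. The column $i=0$ is the complex $\CFa$ of the ambient manifold, filtered by the subcomplexes $\Filt(K,m)=\{i=0,\ j\le m\}$. Hendricks and Manolescu \cite{HM} added a symmetry $\iota_K$ which exchanges the two filtrations. This paper describes how all of this structure changes under cabling.

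Fix coprime integers $p\ge2$ and $q$, with $q$ of either sign. Let $K_{p,q}$ be the cable which winds $p$ times along $K$ and $q$ times around it, and put
\[
\gamma=\frac{(p-1)(q-1)}2 .
\]
Hedden \cite{Hed2} proved that if $q=pn+1$, and $n$ is large enough in terms of a lower bound for $j$, then
\begin{equation}\label{eq:hedden}
H_*\big(\Filt(K_{p,q},\,pj+\gamma+p-1)\big)\cong H_*\big(\Filt(K,j)\big).
\end{equation}
He also showed that the $p-1$ levels between two consecutive such levels have isomorphic homology, and he deduced bounds on $\tau(K_{p,pn+1})$.

Our purpose is to remove the restrictions on $q$ and $j$, to pass from one column to the whole complex, and to include the involution. Define
\begin{equation}\label{eq:defn}
a_r(s)=\fl{\frac{s-\gamma+rq}{p}}\quad(0\le r<p),\qquad
n_r(i,j)=i+\sum_{k<r}a_k(j-i)\quad(0\le r\le p).
\end{equation}
Then $n_0=i$ and $n_p=j$. Given a $\Z\oplus\Z$ filtered complex $C$, let $D_rC$ be the same graded chain complex, with each generator moved from $(i,j)$ to $(n_r(i,j),n_{r+1}(i,j))$. We state our results first in the three-sphere.

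\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot. For $r=0,\dots,p-1$ there are grading-preserving filtered homotopy equivalences
\[
e_r\colon D_r\,\CFK(K_{p,q})\longrightarrow \CFK(K).
\]
Up to filtered homotopy equivalence, $\CFK(K_{p,q})$ is the only complex admitting such equivalences. The isomorphism \eqref{eq:hedden} holds for all $q$ and all $j$.
\end{theorem}

For example, $\CFK(K_{2,1})$ is the unique complex which becomes $\CFK(K)$ when either one of its coordinates is replaced by $\fl{(i+j)/2}$.

The complex of the cable can also be written down. For a complex $X$, put $X_{a,b}=X\{i\le a,\ j\le b\}$ and $X_a=X\{i\le a\}$. For $X=\CFK(K)$, let $\psi\colon X\to X$ be the flip map, a homotopy equivalence taking $X\{j\le b\}$ to $X_b$. Writing $n_r=n_r(i,j)$, set
\begin{equation}\label{eq:cone}
\mathbb X(i,j)=\Cone\Big(\bigoplus_{r=0}^{p-1}X_{n_r,n_{r+1}}\longrightarrow\bigoplus_{r=1}^{p-1}X_{n_r}\Big),
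\qquad (x_r)_r\longmapsto(x_r+\psi x_{r-1})_r ,
\end{equation}
with the grading of the target lowered by one. These are subcomplexes of $\mathbb X=\Cone(X^p\to X^{p-1})$.

\begin{theorem}\label{thm:cone}
There is a $U$-equivariant chain map $\CFK(K_{p,q})\to\mathbb X$ which restricts to a quasi-isomorphism $\CFK(K_{p,q})_{i,j}\to\mathbb X(i,j)$ for every $(i,j)\in\Z^2$.
\end{theorem}

The equivalences $e_r$ and Theorem \ref{thm:cone} are established in Section \ref{sec:proof} for null-homologous knots in any closed oriented three-manifold, in every $\mathrm{Spin}^c$ structure. Our third theorem computes the involution. Recall that $\iota_K^4\simeq\mathrm{id}$.

\begin{theorem}\label{thm:iota}
Let $K\subset S^3$. The equivalences $e_r$ can be chosen so that
\[
e_{p-1-r}\circ\iota_{K_{p,q}}\ \simeq\ \iota_K^{\,2r+1}\circ e_r\qquad(r=0,\dots,p-1)
\]
as skew-filtered maps $D_r\CFK(K_{p,q})\to\CFK(K)$. These relations determine $\iota_{K_{p,q}}$ up to skew-filtered homotopy.
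\end{theorem}

Much has been learned about cables since \cite{Hed2}. In $S^3$, Hom \cite{Hom} computed $\tau(K_{p,q})$, and Hanselman and Watson \cite{HW} described the complex modulo diagonal arrows by immersed curves. Chen, Zemke and Zhou \cite{CZZ} used the link surgery formula to give an algorithm for the full complex of an L-space satellite of a knot in $S^3$. In particular, the fact that $\CFK(K)$ determines $\CFK(K_{p,q})$ in $S^3$ is due to them. In general three-manifolds, Hedden and Raoux \cite{HR} extended the results of \cite{Hed2} on $(p,pn+1)$ cables to rationally null-homologous knots. What Theorems \ref{thm:main} and \ref{thm:cone} add is the recovery of the companion's complex from the cable's, the uniqueness statement, and a closed formula valid in any three-manifold.

Less was known about the involution. Hom, Kang, Park and Stoffregen \cite{HKPS} studied it for odd cables of the figure-eight knot. Kang \cite{Kang} gave a hat-flavored formula for $(p,1)$ cables in terms of a bordered involution of the knot complement; see also \cite{KP,GK}. Hendricks and Mallick \cite{HMal} computed the numerical invariants $\underline V_0$ and $\overline V_0$ of positive cables. To our knowledge, Theorem \ref{thm:iota} is the first formula for $\iota$ on the full complex of an arbitrary cable. We do not determine the involution for knots outside $S^3$.

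The proofs develop Hedden's idea \cite{Hed1,Hed2} of representing companion and cable on one Heegaard diagram by means of a third basepoint. We use $p+1$ basepoints, and control the gradings of all generators with a formula of Hedden and Levine \cite{HL}. The cone \eqref{eq:cone} has the shape of a $p$-term piece of the rational surgery cone of \cite{OSRational}, and its terms are the counterpart of the $p$ shifted curves of \cite{HW}. The vanishing of degree one homotopy classes, which pins down the involution, plays a similar role in the involutive surgery formula of \cite{HHSZ}.

\subsection{Consequences}

\subsubsection{Local equivalence}
A \emph{local map} from $K$ to $J$ is a grading-preserving filtered chain map $\CFK(K)\to\CFK(J)$ which is an isomorphism on homology. Write $K\le J$ if there is one. Write $K\le_\iota J$ if there is one which commutes with $\iota$ up to skew-filtered homotopy. The associated equivalence relations are local equivalence (or $\nu^+$-equivalence) and $\iota$-local equivalence \cite{ZemSum}. Concordant knots are equivalent in both senses.

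\begin{cor}\label{cor:local}
Let $K,J\subset S^3$.
\begin{enumerate}
\item $K_{p,q}\le J_{p,q}$ if and only if $K\le J$.
\item For $p$ odd, $K_{p,q}\le_\iota J_{p,q}$ if and only if $K\le_\iota J$.
\item For $p$ even, $K_{p,q}\le_\iota J_{p,q}$ if and only if $K\le J$. Moreover $\iota_{K_{p,q}}^2\simeq\mathrm{id}$.
\end{enumerate}
The same statements hold with filtered homotopy equivalences in place of local maps.
\end{cor}

Kim and Park \cite{KimPark} showed that satellite operations preserve local equivalence, and (1) gives the converse for cables. Parts (2) and (3) show that the dependence on parity found in \cite{HMal} for $\underline V_0$ and $\overline V_0$ holds for the entire involutive complex. By (3), if $K$ is locally equivalent to the unknot and $p$ is even, then $K_{p,\pm1}$ is $\iota$-locally equivalent to the unknot. Thus no invariant of the $\iota$-local class can show that such a cable is not slice. This applies to the $(2,1)$ cable of the figure-eight knot, which was shown to be non-slice using its branched double cover \cite{DKMPS}.

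\subsubsection{Four-genus bounds}
For $X=\CFK(K)$ and $s\in\Z$, the invariant $V_s(K)$ is the least integer $c$ such that $X_{c,c+s}$ contains a cycle generating $H_0(X)$. It is non-negative, and it vanishes exactly when $s\ge\nu^+(K)$. Recall that $0\le\nu^+(K)\le g_4(K)$.

\begin{cor}\label{cor:V}
For all $K\subset S^3$, all $q$ and all $s$,
\[
V_s(K_{p,q})=\max_{0\le r<p}\big(V_{a_r(s)}(K)-n_r(0,s)\big).
\]
In particular, $\nu^+(K_{p,q})=p\,\nu^+(K)+\gamma$ for every $q>0$.
\end{cor}

Wu \cite{Wu} proved the last equality for positive $q\ge(2\nu^+(K)-1)p-1$. Sato \cite{Sato} proved the inequality $\ge$ in general, and equality for $q>0$ when $\nu^+(K)=g_4(K)$.

\subsubsection{Knots in other three-manifolds}
Let $K\subset Y$ be null-homologous. For a nonzero class $\alpha\in\HFa(Y,\spinc)$, let $\tau_\alpha(K)$ be the least $m$ for which $\alpha$ is in the image of $H_*(\Filt(K,m))$. Put $\widehat A_a=X\{\max(i,j-a)=0\}$ with $X=\CFK(Y,K,\spinc)$, and let $\hat v,\hat h\colon\widehat A_a\to\CFa(Y,\spinc)$ be the usual maps. That is, $\hat v$ is projection to $i=0$, and $\hat h$ is projection to $j=a$ followed by $U^a\psi$. We also write $\hat v$ for the inclusion of $\Filt(K,a)$.

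\begin{cor}\label{cor:tau}
Given $m\in\Z$, let $k\in\{0,\dots,p-1\}$ be the index for which $p$ divides $m+1-\gamma+kq$, and put $a_r=a_r(m)$. Then $\Filt(K_{p,q},m)$ is quasi-isomorphic to the cone of
\[
\widehat A_{a_0}\oplus\dots\oplus\widehat A_{a_{k-1}}\oplus\Filt(K,a_k)\longrightarrow\CFa(Y,\spinc)^{k},\qquad
(x_r)_{r=0}^k\longmapsto(\hat vx_r+\hat hx_{r-1})_{r=1}^k .
\]
We have $\tau_\alpha(K_{p,q})\le m$ if and only if there are homology classes $x_0,\dots,x_k$ of these summands with $\hat v_*x_0=\alpha$ and $\hat v_*x_r=\hat h_*x_{r-1}$ for $1\le r\le k$. For every $q$,
\[
\tau_\alpha(K)=\fl{\frac{\tau_\alpha(K_{p,q})-\gamma}{p}}.
\]
\end{cor}

At the end of Section \ref{sec:cor} we recover the rest of Hedden's theorem from this, with an explicit bound on $q$.

\section{Proof of Theorems}\label{sec:proof}

\subsection{Notational background}

A \emph{complex} is a chain complex with a finite basis over $\F[U,U^{-1}]$. Each generator $U^kx$ has a position in $\Z^2$, multiplication by $U$ lowers both coordinates by one, and the differential raises neither. For knots in $S^3$, complexes are also $\Z$-graded, with $U$ of degree $-2$. All maps are $U$-equivariant, and a map is \emph{filtered} if it raises neither coordinate. Let $\overline C$ be $C$ with its coordinates exchanged. A \emph{skew-filtered} map $C\to C'$ is a filtered map $C\to\overline{C'}$.

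Let $K\subset Y$ be a null-homologous knot with Seifert surface $F$. In a Heegaard diagram $(\Sigma,\al,\be,w,z)$ for $K$ we orient $\Sigma$ as the boundary of the handlebody $H_\alpha$. The knot runs from $z$ to $w$ in $H_\alpha$, and from $w$ to $z$ in $H_\beta$. The complex $\CFK(Y,K,\spinc)$ is generated by triples $[\x,i,j]$ with $\spinc_w(\x)=\spinc$ and $j-i=A(\x)$. A disk $\phi\in\pi_2(\x,\y)$ contributes $[\y,i-n_w(\phi),j-n_z(\phi)]$ to the differential, and $A(\x)-A(\y)=n_z(\phi)-n_w(\phi)$. For the cable we use the Seifert class $p[F]$. We need three known facts.

\smallskip\noindent
\textbf{Alexander gradings} \cite[Proposition 1.3]{HL}. Let $\lambda\subset\Sigma$ be a smooth closed curve made of an arc from $z$ to $w$ missing $\al$ and an arc from $w$ to $z$ missing $\be$. Let $P$ be a $2$-chain representing the Seifert class, whose boundary is $\lambda$ plus a combination of the circles in $\al$ and $\be$. Then
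\begin{equation}\label{eq:HL}
2A(\x)=\hat\chi(P)+2n_\x(P)-n_w(P)-n_z(P).
\end{equation}
Here $\hat\chi$ is the Euler measure. The multiplicity of $P$ at a point of its boundary is the average over the adjacent regions, and $n_\x$ is the sum of the multiplicities at the coordinates of $\x$. When $\spinc$ is torsion we also have $2A=\mathrm{gr}_w-\mathrm{gr}_z$, the difference of the Maslov gradings defined by the two basepoints \cite{ZemGr}.

\smallskip\noindent
\textbf{Naturality} \cite{JTZ,ZemLink}. A sequence of Heegaard moves between two diagrams for $(Y,K,w,z)$ induces a filtered homotopy equivalence, whose filtered homotopy class does not depend on the sequence. Hence diffeomorphisms of based knots induce maps which depend only on their isotopy classes. Forgetting one basepoint gives the corresponding maps for the based three-manifold. In particular a homotopy class of paths from $z$ to $w$ induces an equivalence $CF^\infty(Y,z)\to CF^\infty(Y,w)$ respecting the filtration by powers of $U$. We take $\psi$ to be the map induced by the arc $K\cap H_\beta$. In $S^3$ there is only one grading-preserving filtered equivalence up to homotopy, so any one will do.

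\smallskip\noindent
\textbf{The involution} \cite[Section 6]{HM}. Let $\eta$ be the tautological identification of the complexes of $(\Sigma,\al,\be,w,z)$ and $(-\Sigma,\be,\al,z,w)$. It commutes with the maps above. Let $\omega_K$ be the half twist, a diffeomorphism supported near $K$ which slides each basepoint forward along $K$ to the position of the other. Then $\iota_K=(\omega_K)_*\circ\eta$. One has $\iota_K^2\simeq(\omega_K^2)_*$, and $\iota_K^4\simeq\mathrm{id}$ by \cite{Sar,ZemQuasi}.

\smallskip
We also record the elementary properties of the functions \eqref{eq:defn}.

\begin{lemma}\label{lem:arith}
\begin{enumerate}
\item $n_0=i$, $n_p=j$, and $n_r(i+1,j+1)=n_r(i,j)+1$.
\item Each $n_r$ is non-decreasing in $i$ and in $j$.
\item $n_r(j,i)=n_{p-r}(i,j)$.
\item For any two points of $\Z^2$, the sequence $r\mapsto n_r(i,j)-n_r(i',j')$ is monotone.
\end{enumerate}
\end{lemma}

\begin{proof}
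The numbers $s-\gamma+rq$ run through all residues modulo $p$. So $\sum_ra_r(s)=s-\gamma+\frac{(p-1)q}2-\frac{p-1}2=s$, which gives (1). Raising $s$ by one raises exactly one $a_r(s)$ by one, which gives (2). Since $(p-1)q-\gamma=\gamma+p-1$, we have
\[
a_{p-1-r}(-s)=\fl{\frac{p-1-(s-\gamma+rq)}p}=-a_r(s),
\]
and (3) follows by summing. The increments of the sequence in (4) are $a_r(j-i)-a_r(j'-i')$. They are all $\ge0$ if $j-i\ge j'-i'$, and all $\le0$ otherwise.
\end{proof}

By (1) and (2), $D_rC$ is a complex, and filtered maps and homotopies remain filtered after applying $D_r$. By (3), $D_r\overline C=\overline{D_{p-1-r}C}$.

\subsection{The changes of filtration}

We begin with the general form of the first assertion of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:mainY}
Let $K\subset Y$ be null-homologous, let $\spinc\in\mathrm{Spin}^c(Y)$, and put $X=\CFK(Y,K,\spinc)$ and $C=\CFK(Y,K_{p,q},\spinc)$. There are filtered homotopy equivalences $e_r\colon D_rC\to X$ for $0\le r<p$, which preserve gradings if $\spinc$ is torsion. For $0<r<p$ there is a homotopy $H_r$ from $e_r$ to $\psi e_{r-1}$ which takes $C\{n_r\le b\}$ into $X_b$ for all $b$. Moreover, \eqref{eq:hedden} holds for all $j$.
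\end{theorem}

The proof uses one Heegaard diagram, which we now construct. Identify a tubular neighborhood of $K$ with $W=\{(\zeta,u)\in\mathbb C\times\R/\Z:|\zeta|\le2\}$, preserving orientation and using the Seifert framing. Arrange that $K=\{\zeta=0\}$ is oriented by \emph{decreasing} $u$. Fix a small $\epsilon>0$, and place the basepoints $w$ and $z$ of $K$ at $u=\epsilon$ and $u=-\epsilon$. Thus the $\beta$-arc of $K$ is the short one. Let $W_1=\{|\zeta|\le1\}$, and give $T=\partial W_1$ coordinates $(u,v)\in\R^2/\Z^2$, where $\zeta=e^{2\pi\sqrt{-1}\,v}$. The cable is the curve
\[
L(t)=(t,\ tq/p)\in T,\qquad t\in\R/p\Z,
\]
oriented by decreasing $t$.

Choose a Heegaard splitting of $Y$, of genus $g$, in which $H_\beta$ is the boundary sum of $W_1$ and another handlebody along a tiny generic disk $\Delta\subset T$. Take $\beta_g=\mu=\{u=\frac12\}$, with the other $\beta$ circles disjoint from $T$. The coordinates $(u,v)$ are positively oriented on $\Sigma$. Put
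\[
w_0=L(\epsilon),\qquad w_r=L(r)\quad(0<r<p),\qquad w_p=L(p-\epsilon),\qquad \delta=L([\epsilon,p-\epsilon]).
\]
Start with generic $\alpha$ circles which are strongly $\spinc$-admissible for $w_0$. Push them off $\delta$ by finger moves along $\delta$ and past its end $w_p$. This preserves admissibility, since part of every old region survives. Call the resulting diagram $\mathcal H$.

The arc $\delta$ misses $\al$, and the rest of $L$ misses $\be$. So $(\mathcal H,w_0,w_p)$ is a diagram for $K_{p,q}$. Next choose a smooth function $\varphi\colon\R/\Z\to\R$ with $\varphi(u)=(u-\frac12)q/p$ on $[\epsilon,1-\epsilon]$, and consider the curves
\[
\lambda_r=\{v=(r+\tfrac12)q/p+\varphi(u)\}\subset T,\qquad 0\le r<p.
\]
The curve $\lambda_r$ consists of $L([r+\epsilon,r+1-\epsilon])$, which misses $\al$, and an arc in $\{|u|\le\epsilon\}$, which misses $\be$. The ends of these arcs lie in the same regions of $\mathcal H$ as $w_r$ and $w_{r+1}$. So $(\mathcal H,w_r,w_{r+1})$ is a diagram for a knot $K^r\subset W$ isotopic to $K$. As these knots are null-homologous, all the $w_r$ assign the same $\mathrm{Spin}^c$ structure to a generator and the same multiplicity to a periodic domain. In particular $\mathcal H$ is admissible for each of them.

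Let $A$ be the Alexander grading for $(w_0,w_p)$, and let $A_r$ be the one for $(w_r,w_{r+1})$.

\begin{lemma}\label{lem:grading}
Every generator $\x$ of $\mathcal H$ satisfies $A_r(\x)=a_r(A(\x))$ for all $r$.
\end{lemma}

\begin{proof}
We regard $2$-chains as multiplicity functions. Let $\lambda=\{v=0\}$, oriented by decreasing $u$. Since $\lambda$ is the Seifert longitude, $[F]$ is represented by a $2$-chain $P$ whose boundary is $\lambda$ plus a combination of the $\alpha$ circles and $\beta_1,\dots,\beta_{g-1}$. On the preimage of $T-\Delta$ in $\R^2$, the functions $P$ and $\fl{-v}$ have the same jumps across the lifts of $\lambda$. Hence $f=P-\fl{-v}$ jumps only across $\al$, and so it is constant along the lift $\{(t,tq/p)\}$ of $\delta$. Adding a multiple of $\Sigma$ to $P$, we arrange that $f=0$ there.

The functions
\[
Q_r=\fl{(r+\tfrac12)q/p+\varphi(u)-v}-\fl{-v},\qquad
Q=\fl{qu-pv}-q\fl{u-\tfrac12}-p\fl{-v}
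\]
are $\Z^2$-periodic, so they are $2$-chains on $T$. Extend each to $\Sigma$ by its constant value on $\Delta$. Modulo $\alpha$ and $\beta$ circles, $P+Q_r$ has boundary $\lambda_r$ and $pP+Q$ has boundary $L$. Up to multiples of $\Sigma$, the chains $Q_r$ and $Q$ are supported in $W$. Thus $P+Q_r$ and $pP+Q$ represent $[F]$ and $p[F]$, and we may use them in \eqref{eq:HL}.

Let $x_g=(\frac12,v)$ be the coordinate of $\x$ on $\mu$. For $Q'=Q_r$ or $Q'=Q$ we claim that
\[
\hat\chi(Q')+2n_\x(Q')=2Q'(x_g).
\]
On the flat torus $T$ the Euler measure of $Q'$ is zero, because each of its boundary curves has total geodesic curvature zero. If $Q'$ has multiplicity $c$ on $\Delta$, then passing from $T$ to $\Sigma$ changes $\hat\chi$ by $(2-2g)c$. The other $g-1$ coordinates of $\x$ contribute $2(g-1)c$ to $2n_\x$. This proves the claim.

Put $\kappa=\frac12\hat\chi(P)+n_\x(P)+\frac12$. At both $L(r+\epsilon)$ and $L(r+1-\epsilon)$, the chain $P+Q_r$ has multiplicities $0$ and $-1$ on the two sides of $\lambda_r$. So \eqref{eq:HL} gives
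\[
A_r(\x)=\kappa+\fl{(r+\tfrac12)q/p-v}-\fl{-v}.
\]
In particular $\kappa$ is an integer, and we choose the lift $v\in\R$ for which $\fl{-v}=\kappa$. With $\ell=\fl{q/2-pv}$ we obtain
\[
A_r(\x)=\fl{\frac{\ell+rq}p}.
\]

Now $pP+Q=pf+\fl{qu-pv}-q\fl{u-\frac12}$. Its average multiplicity is $q-\frac12$ at $w_0$ and $-q(p-1)-\frac12$ at $w_p$. The average of $\fl{u-\frac12}$ at $x_g$ is $-\frac12$, so $Q(x_g)=\ell+\frac q2-p\kappa$. Therefore
\[
2A(\x)=p(2\kappa-1)+(2\ell+q-2p\kappa)+1+q(p-2)=2\ell+(p-1)(q-1).
\]
Thus $\ell=A(\x)-\gamma$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mainY}]
Compute $C$ from $(\mathcal H,w_0,w_p)$. By Lemma \ref{lem:grading}, the rule
\begin{equation}\label{eq:iso}
[\x,i,j]\longmapsto[\x,\ n_r(i,j),\ n_{r+1}(i,j)]
\end{equation}
is a bijection onto the generators of $\CFK(\mathcal H,w_r,w_{r+1})$, and $n_r=i+\sum_{k<r}A_k(\x)$. For $\phi\in\pi_2(\x,\y)$ we have $\sum_{k<r}(A_k(\x)-A_k(\y))=n_{w_r}(\phi)-n_{w_0}(\phi)$. So a disk which lowers $i$ by $n_{w_0}(\phi)$ lowers $n_r$ by $n_{w_r}(\phi)$. Both differentials count the same disks, so \eqref{eq:iso} is an isomorphism of filtered complexes
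\[
D_rC\cong\CFK(\mathcal H,w_r,w_{r+1}).
\]
For torsion $\spinc$ it preserves gradings, since $\mathrm{gr}_{w_0}-\mathrm{gr}_{w_r}=2\sum_{k<r}A_k$.

The curve $\lambda_r$ is a graph over the $u$ circle. Contracting it radially gives an ambient isotopy, supported in $W$, which takes $(K^r,w_r,w_{r+1})$ to $(K,w,z)$ and changes the $u$ coordinates of the basepoints by at most $\epsilon$. Let $\sigma_r$ be its time-one map. Define $e_r$ to be \eqref{eq:iso} followed by $(\sigma_r)_*$.

If we remember only the filtration $n_r$, then $C$ is $CF^\infty(\mathcal H,w_r)$. On this complex $e_r$ is induced by a path from $w_r$ to $w$, and $\psi e_{r-1}$ is induced by a path from $w_r$ to $z$ followed by the short arc from $z$ to $w$. Both paths lie in $W$, and $u$ is almost constant along them. They are therefore homotopic, and naturality provides $H_r$.

Finally, the subcomplex $\{n_0=0,\ n_1\le j\}$ of the column $i=0$ of $C$ is exactly $\Filt(K_{p,q},pj+\gamma+p-1)$. So $e_0$ induces \eqref{eq:hedden}.
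\end{proof}

\subsection{Proof of Theorem \ref{thm:cone}}

We prove the theorem for arbitrary $(Y,K,\spinc)$. The following Mayer--Vietoris sequence will be used twice.

\begin{lemma}\label{lem:MV}
Let $E$ be a chain complex over $\F$ with a basis, and let $E_0,\dots,E_p$ be subcomplexes spanned by basis elements. Suppose that for each basis element $b$, the set $\{r:b\in E_r\}$ is an initial or a final segment of $\{0,\dots,p\}$, possibly empty. Then
\[
0\longrightarrow E_0\cap E_p\longrightarrow\bigoplus_{r=0}^{p-1}E_r\cap E_{r+1}\longrightarrow\bigoplus_{r=1}^{p-1}E_r\longrightarrow0
\]
is exact, where the maps are the diagonal and $(c_r)\mapsto(c_r+c_{r-1})$.
\end{lemma}

\begin{proof}
If $b$ lies in $E_0$ and $E_p$, then it lies in every $E_r$, so the diagonal is defined. Exactness can be checked one basis element at a time. If the segment is everything, we get the exact sequence $0\to\F\to\F^p\to\F^{p-1}\to0$. If it is $\{0,\dots,k\}$ with $k<p$, the first term vanishes and the second map is a triangular isomorphism $\F^k\to\F^k$. Final segments are symmetric, and the empty segment contributes nothing.
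\end{proof}

Fix $(i,j)$, and let $E_r\subset C$ be spanned by the generators at positions $(i',j')$ with $n_r(i',j')\le n_r(i,j)$. Lemma \ref{lem:arith}(4) is the hypothesis of Lemma \ref{lem:MV}, and $E_0\cap E_p=C_{i,j}$. So the diagonal is a quasi-isomorphism
\[
C_{i,j}\longrightarrow\Cone\Big(\bigoplus_{r=0}^{p-1}E_r\cap E_{r+1}\to\bigoplus_{r=1}^{p-1}E_r\Big).
\]
By Theorem \ref{thm:mainY}, the rule $\big((c_r),(d_r)\big)\mapsto\big((e_rc_r),(e_rd_r+H_rc_{r-1})\big)$ is a chain map from this cone to $\mathbb X(i,j)$. It is a quasi-isomorphism, because $e_r$ restricts to homotopy equivalences $E_r\cap E_{r+1}\to X_{n_r,n_{r+1}}$ and $E_r\to X_{n_r}$. The composite is $c\mapsto\big((e_rc),(H_rc)\big)$, which is independent of $(i,j)$. This is the required map $C\to\mathbb X$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Only the uniqueness remains. From here to the end of the section, $Y=S^3$. Call a graded complex \emph{standard} if, for each $0<r<p$, it is homotopy equivalent with respect to the single filtration $n_r$ to $\F[U,U^{-1}]$, with $1$ in grading and filtration level zero. If $D_rC\simeq\CFK(K)$ for all $r$, then $C$ is standard, since $\CFK(K)$ filtered by $i$ is $CF^\infty(S^3)$. By Lemma \ref{lem:arith}(3), $\overline C$ is then standard too.

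Write $[C,C']$ for the set of filtered homotopy classes of grading-preserving filtered chain maps.

\begin{prop}\label{prop:maps}
If $C$ and $C'$ are standard, then the natural map
\[
[C,C']\longrightarrow\prod_{r=0}^{p-1}[D_rC,D_rC']
\]
is injective. Its image consists of the tuples whose entries all induce the same map $H_*(C)\to H_*(C')$.
\end{prop}

\begin{proof}
Let $E=\Hom_{\F[U,U^{-1}]}(C,C')$. It has an $\F$-basis of maps which send one basis element $x$ to a generator $U^ky$ and the other basis elements to zero. Let $E_r$ be the subcomplex of maps which do not raise $n_r$. By Lemma \ref{lem:arith}(4), applied to the positions of $x$ and $U^ky$, Lemma \ref{lem:MV} applies. It gives an exact sequence
\[
\bigoplus_{r=1}^{p-1}H_1(E_r)\to[C,C']\to\bigoplus_{r=0}^{p-1}[D_rC,D_rC']\to\bigoplus_{r=1}^{p-1}H_0(E_r).
\]
Since $C$ and $C'$ are standard, $H_*(E_r)\cong\F[U]$ for $0<r<p$, generated in degree zero. So $H_1(E_r)=0$, and a class in $H_0(E_r)\cong\F$ is determined by the map it induces on homology.
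\end{proof}

Now suppose that $D_rC'\simeq\CFK(K)$ for all $r$, and let $C=\CFK(K_{p,q})$. Choose mutually inverse equivalences between $D_rC$ and $D_rC'$. There is only one graded automorphism of $\F[U,U^{-1}]$, so the maps they induce on homology do not depend on $r$. By Proposition \ref{prop:maps} they come from filtered maps $C\to C'$ and $C'\to C$. By the injectivity in the proposition, both composites are filtered homotopic to the identity. \qed

\subsection{Proof of Theorem \ref{thm:iota}}

The relations determine $\iota_{K_{p,q}}$ by Proposition \ref{prop:maps}, applied to maps $C\to\overline C$. To prove them, we realize the half twist of the cable by an isotopy which also carries $K^r$ to $K^{p-1-r}$. We will recognize its effect on these knots by the following lemma.

\begin{lemma}\label{lem:twist}
Let $\rho$ be the time-one map of an isotopy supported in the interior of $W$. Suppose that $\rho$ preserves the oriented knot $K$ and exchanges $w$ and $z$. Suppose also that the total change in $u$ along the track of $w$ is within $\frac12$ of $-r$, where $r\in\Z$. Then $\rho$ is isotopic to $\omega_K^{2r+1}$ through diffeomorphisms preserving $K$ and $\{w,z\}$.
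\end{lemma}

\begin{proof}
Under $\omega_K^{2r+1}$ the $u$ coordinate of $w$ changes by $-r-2\epsilon$. Composing with its inverse, we are reduced to a map which fixes $w$ and $z$, and for which the track of $w$ is null-homotopic in $W$. After an isotopy we may assume that this map is the identity on a smaller tubular neighborhood $W'$ of $K$. On $\overline{W-W'}\cong T^2\times[0,1]$ it is isotopic, relative to the boundary, to a product of meridional and longitudinal twists along $T^2$ \cite[Lemma 3.5]{Wal}. The longitudinal exponent is detected by the image of an arc from $\partial W$ to $w$. It is thus the class of the track of $w$ in $\pi_1(W)$, which is zero. The meridional twists are undone by rotating $W'$ about $K$.
\end{proof}

For $0<k<p$, let $c_k(t)$ be the straight chord from $L(t)$ to $L(t+k)$ in the meridian disk $W_1\cap\{u=t\}$. Fix $r$, and let $k$ range over those elements of $\{r,r+1\}$ with $0<k<p$. Consider the graph
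\[
G_r=L\cup\bigcup_kc_k(0).
\]
Mark the points $w_0$ and $w_p$ on $L$, and mark a point $w_k$ on $c_k(0)$ next to its end $L(k)$. Push $\delta$ slightly into $H_\alpha$ and the rest of $L$ slightly into $H_\beta$, so that $G_r$ meets $\Sigma$ in the marked points.

In each handlebody, $G_r$ is an unknotted tree disjoint from the compressing disks. Indeed, one tree is parallel to $\delta$, and the other lies in the meridian disk $u=0$, up to a small isotopy. Let $N_r$ be a regular neighborhood of $G_r$, and let $M_r$ be its exterior, with a meridional suture at each marked point. Then $\mathcal H$, punctured at the marked points, is a sutured Heegaard diagram for $M_r$.

The meridian disks at the marked points cut $N_r$ into two balls. Any two marked points therefore determine a knot, made of an unknotted arc in each ball. Changing these arcs by isotopies of the balls does not affect any diagram for $M_r$. The pair $(w_0,w_p)$ gives $L$, and the pair $(w_r,w_{r+1})$ gives $K^r$.

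\begin{lemma}\label{lem:isotopy}
There is an ambient isotopy supported in $W$ whose time-one map $\rho$ takes $N_r$ to $N_{p-1-r}$, exchanges the $\alpha$ and $\beta$ balls, and takes each marked point $w_k$, including $w_0$ and $w_p$, to $w_{p-k}$. It preserves $L$ throughout, and acts on $(L,w_0,w_p)$ as the half twist. The $u$ coordinate of $w_r$ changes by $-r$, up to an error of $2\epsilon$.
\end{lemma}

\begin{proof}
At time $s\in[0,1]$, place the $k$th chord at $c_k(-sk)$. Place $w_0$ at $L((1-2s)\epsilon)$ and $w_p$ at $L((1-s)(p-\epsilon)+s\epsilon)$. The inequalities
\[
-sk<(1-2s)\epsilon<(1-s)k<(1-s)(p-\epsilon)+s\epsilon<p-sk
\]
hold at $s=0$ and $s=1$, and hence for all $s$. So $w_0$ and $w_p$ always separate the initial ends of the chords from their terminal ends. If there are two chords, their $u$ coordinates differ by $s$. They are therefore disjoint for $0<s<1$, and at $s=0,1$ they share only an endpoint. We obtain an isotopy of the regular neighborhood together with its marked disks.

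At time one, the chord $c_k(-k)$ runs from $L(p-k)$ to $L(0)$, so it is $c_{p-k}(0)$ reversed. Finish by sliding its marked point to the other end, which does not change $u$. Thus $w_k$ has moved by $-k$ in the $u$ direction. The points $w_0$ and $w_p$ have each moved forward along $L$ to the position of the other, and $w_0$ has moved by $-2\epsilon$.
\end{proof}

Let $\overline{\mathcal H}=(-\Sigma,\be,\al)$. Since $\rho$ exchanges the two balls, $\rho(\overline{\mathcal H})$ and $\mathcal H$ are both diagrams for the sutured manifold $M_{p-1-r}$. They are therefore connected by isotopies, handleslides and stabilizations which avoid all the marked points \cite[Section 2]{JTZ}. Let $\Psi$ be the composite of the associated maps, and put
\[
\mathcal I=\Psi\circ\rho_*\circ\eta .
\]
This map can be formed using any one of the basepoints. The curves it counts do not depend on that choice, and each version preserves the Maslov grading of its basepoint. The isomorphisms \eqref{eq:iso} multiply each $\x$ by the unique power of $U$ which matches these gradings. So all versions are one and the same map $\mathcal I\colon C\to C$.

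For the pair $(w_0,w_p)$, the map $\rho$ is the half twist, so $\mathcal I$ represents $\iota_{K_{p,q}}$. For the pair $(w_r,w_{r+1})$, naturality gives
\[
e_{p-1-r}\circ\mathcal I\simeq(\sigma_{p-1-r}\,\rho\,\sigma_r^{-1})_*\circ\eta\circ e_r .
\]
The diffeomorphism on the right preserves the oriented knot $K$ and exchanges its basepoints. Under it $w$ travels to $w_r$, then to $w_{p-r}$, and then to $z$, and its $u$ coordinate changes by $-r$ up to an error of $4\epsilon$. By Lemma \ref{lem:twist},
\[
e_{p-1-r}\circ\mathcal I\simeq(\omega_K^{2r+1})_*\circ\eta\circ e_r\simeq\iota_K^{2r+1}\circ e_r .
\]
The representative $\mathcal I$ depends on $r$. However, any two representatives of $\iota_{K_{p,q}}$ are skew-filtered homotopic, and by Lemma \ref{lem:arith} the homotopy is also skew-filtered as a map $D_rC\to D_{p-1-r}C$. So the relation holds for every representative and every $r$. \qed

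\section{Proof of Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:local}]
By Theorem \ref{thm:main} and Proposition \ref{prop:maps}, homotopy classes of local maps $f$ from $K_{p,q}$ to $J_{p,q}$ correspond to arbitrary tuples $(f_0,\dots,f_{p-1})$ of homotopy classes of local maps from $K$ to $J$. The correspondence respects composition, so $f$ is an equivalence exactly when every $f_r$ is one. This proves (1). By Theorem \ref{thm:iota} and the injectivity in Proposition \ref{prop:maps}, $f$ commutes with $\iota$ if and only if
\begin{equation}\label{eq:commute}
f_{p-1-r}\,\iota_K^{2r+1}\simeq\iota_J^{2r+1}f_r\qquad\text{for all }r.
\end{equation}

Let $p$ be odd. For $r=(p-1)/2$, condition \eqref{eq:commute} says that $f_r$ intertwines $\iota_K^p$ and $\iota_J^p$. Since $\iota^p\simeq\iota^{\pm1}$, it intertwines $\iota_K$ and $\iota_J$. Conversely, if a local map does so, we may take every $f_r$ equal to it. This proves (2).

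Let $p$ be even, and let $f'$ be any local map from $K$ to $J$. For $r<p/2$ put
\[
f_r=f',\qquad f_{p-1-r}=\iota_J^{2r+1}f'\,\iota_K^{-(2r+1)} .
\]
Then \eqref{eq:commute} holds for $r<p/2$ by definition. It holds for the remaining indices because the exponents for $r$ and $p-1-r$ add up to $2p$, and $\iota^{2p}\simeq\mathrm{id}$. For the same reason, every component of $\iota_{K_{p,q}}^2$ is homotopic to the identity. Together with (1), this proves (3). If $f'$ is an equivalence then so is each $f_r$, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:V}]
In $S^3$ each map $H_*(X_a)\to H_*(X)$ is injective. So the long exact sequence of the cone shows that $\mathbb X(i,j)$ contains a cycle generating $H_0(\mathbb X)$ if and only if every $X_{n_r,n_{r+1}}$ contains a cycle generating $H_0(X)$. For $(i,j)=(c,c+s)$, this condition reads
\[
c+n_r(0,s)\ge V_{a_r(s)}(K)\qquad\text{for all }r.
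\]
Theorem \ref{thm:cone} now gives the formula for $V_s$.

If $V_s(K_{p,q})=0$, then the term $r=0$ shows that $a_0(s)\ge\nu^+(K)$, that is, $s\ge p\nu^+(K)+\gamma$. Conversely, let $q>0$ and $s=p\nu^+(K)+\gamma$. Then $a_r(s)\ge\nu^+(K)\ge0$ for all $r$. Hence $V_{a_r(s)}(K)=0$ and $n_r(0,s)\ge0$, and so $V_s(K_{p,q})=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tau}]
We identify the copies of $\HFa(Y,\spinc)$ for the two knots by $e_0$. We have $\Filt(K_{p,q},m)=C_{0,m}/C_{-1,m}$. By Theorem \ref{thm:cone}, in its general form, this is quasi-isomorphic to $\mathbb X(0,m)/\mathbb X(-1,m)$. The index $k$ is the one with $a_k(m+1)=a_k(m)+1$. Thus
\[
n_r(-1,m)=n_r(0,m)-1\quad\text{for }r\le k,\qquad n_r(-1,m)=n_r(0,m)\quad\text{for }r>k.
\]
After multiplying by powers of $U$, the $r$th summand in the source of the quotient cone is $\widehat A_{a_r}$ for $r<k$, is $\Filt(K,a_k)$ for $r=k$, and is zero for $r>k$. The $r$th summand in the target is $\CFa(Y,\spinc)$ for $r\le k$, and is zero otherwise. This is the stated cone.

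The first component of the map $C\to\mathbb X$ is $e_0$. So the inclusion of $\Filt(K_{p,q},m)$ in $\CFa(Y,\spinc)$ corresponds to the map $\hat vx_0$ on the cone. The criterion for $\tau_\alpha$ follows from the long exact sequence. For $m=pj+\gamma+p-1$ we have $k=0$. Hence $\tau_\alpha(K_{p,q})\le pj+\gamma+p-1$ if and only if $\tau_\alpha(K)\le j$, which is the last formula.
\end{proof}

We close by returning to the intermediate levels in Hedden's theorem. Suppose that $q>0$ and $q\ge p(g(F)-j)$, and let $m=pj+\gamma+l$ with $0\le l\le p-2$. Then $k\ge1$, $a_0=j$, and $a_r\ge g(F)$ for $r\ge1$. Knot Floer homology vanishes in Alexander gradings above $g(F)$ \cite{OSKnots}, so $\hat v$ is a quasi-isomorphism on every summand after the first. Corollary \ref{cor:tau} therefore gives
\[
H_*\big(\Filt(K_{p,q},\,pj+\gamma+l)\big)\cong H_*(\widehat A_j),\qquad l=0,\dots,p-2,
\]
compatibly with the maps to $\HFa(Y,\spinc)$. This identifies the groups which were shown in \cite{Hed2} to be isomorphic to one another for large $n$. Take $j=\tau_\alpha(K)$, with $q$ in the range above. Then $\tau_\alpha(K_{p,q})$ equals $p\tau_\alpha(K)+\gamma$ if $\alpha\in\hat v_*H_*(\widehat A_j)$, and equals $p\tau_\alpha(K)+\gamma+p-1$ otherwise.

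\end{document}
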